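# Nilpotent orbits, continuous spectrum, and branching laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be an irreducible unitary representation of a connected linear reductive group $G$, and let $H$ be a reductive subgroup. We prove that $\pi|_H$ is a countable sum of series of induced representations. Each series carries Lebesgue measure on a whole affine subspace and has constant multiplicity. The union of the directions of these subspaces is computed from the nilpotent orbits attached to $\pi$. Two conjectures of Kobayashi follow. The same decomposition theorem holds for $L^2(X)$, where $X$ is any smooth real quasi-projective $H$-variety.

&nbsp;

One of the basic expectations of the orbit method is that restricting a representation to a subgroup $H$ corresponds to projecting a coadjoint orbit to $\mathfrak h^*$. Brylinski and Kostant [3] classified the pairs of simple groups that share a nilpotent orbit. They proposed that the action of $H$ on a nilpotent orbit should predict how the corresponding representation decomposes. Shared orbits are the extreme case, in which $H$ acts with an open orbit.

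In general a restriction is a direct integral. It may involve nontempered representations, and continuous spectra of several dimensions at once. Many cases have been computed. To our knowledge, however, no general result describes the measure or the multiplicities. Even a singular continuous part, or an infinite bounded set of atoms, had not been excluded.

In this paper we determine the form of every such decomposition. We also show that the nilpotent orbits of $\pi$ give the exact number of continuous parameters.

The closest earlier work is the following. Kobayashi [14] proved that if the Harish-Chandra module of $\pi$ is an algebraic direct sum of irreducible $\mathfrak h$-modules, then its associated variety projects into the nilpotent cone. He conjectured, for symmetric pairs, that a Hilbert direct sum decomposition forces such an algebraic one [15]. He also conjectured that the associated variety of each summand is the projection of that of $\pi$ [16]. We prove both statements for all reductive $H$, and also the converse of his theorem. Kitagawa [12] showed that the summands all have the same associated variety. He also described the Zariski closure of the spectrum by affine subspaces. The papers [7, 8] study the asymptotics of the spectrum. For $L^2(X)$, results of the kind proved here were known for real spherical $X$ [5, 18].

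## 1. The spectrum of a restriction and the associated variety

Let $H_{\mathbb C}\subset G_{\mathbb C}$ be connected reductive algebraic groups defined over $\mathbb R$, with Lie algebras $\mathfrak h\subset\mathfrak g$. Let $H\subset G$ be the identity components of their groups of real points. Choose a Cartan involution of $G$ preserving $H$, with maximal compact subgroups $K_H\subset K$. Let $\mathrm{pr}:\mathfrak g^*\to\mathfrak h^*$ be the projection.

For a finitely generated module $Y$ over an enveloping algebra, $\mathrm{AV}(Y)$ is the support of $\operatorname{gr}Y$ for a good filtration. Let $\pi$ be an irreducible unitary representation of $G$ with Harish-Chandra module $V$. Then $\mathrm{AV}(\pi)=\mathrm{AV}(V)$ is a finite union of nilpotent $K_{\mathbb C}$-orbits. The largest of these are Lagrangian in a single nilpotent coadjoint orbit $O_\pi$, and $\mathrm{AV}(\pi)\subset\overline{O_\pi}$ [20].

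Let $T\subset H_{\mathbb C}$ be the complexification of a maximally split Cartan subgroup. Write $W$ for the Weyl group, $\Lambda$ for the character lattice, and $E=\Lambda\otimes\mathbb R$. A trace form gives a rational inner product on $E$, which we extend bilinearly to $\mathfrak t^*=E+iE$. We identify the center $Z(\mathfrak h)$ of $U(\mathfrak h)$ with $\mathbb C[\mathfrak t^*]^W$. Let $\chi:\mathfrak h^*\to\mathfrak t^*/W$ be the quotient map. The direction of an affine subspace $B\subset E$ is written $\vec B$.

Let $P=MAN$ be a standard parabolic subgroup of $H$, and regard $\mathfrak a_P^*=(\operatorname{Lie}A)^*$ as a subspace of $E$. Call $y\in\mathfrak a_P^*$ *regular* if it is orthogonal to no root of $A$. Let $\sigma$ be an irreducible unitary representation of $M$ with real infinitesimal character $x_\sigma\in E$, so that $x_\sigma\perp\mathfrak a_P^*$. We use Vogan's reduction to real infinitesimal character [13, Theorem 16.10]:

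(R) *For regular $y$ the representation $I(P,\sigma,y)=\operatorname{Ind}_P^H(\sigma\otimes e^{iy})$ is irreducible, with infinitesimal character $x_\sigma+iy$. Every irreducible unitary representation of $H$ has this form.*

A *series* $S$ is given by a triple $(P,\sigma,B)$. Here $B\subset\mathfrak a_P^*$ is an affine subspace with rational direction that contains a regular point. The map $y\mapsto I(P,\sigma,y)$ carries Lebesgue measure on $B$ to a measure class on the unitary dual of $H$. We identify two series that give the same class. Let $\Pi_S$ be the multiplicity-free direct integral over this class. If $B$ is a point, then $\Pi_S$ is irreducible.

**Theorem 1.** *There is a countable set $\mathcal S$ of mutually singular series, and there are constants $m_S\in\{1,2,\dots,\infty\}$, such that:*

(i) $\pi|_H\simeq\bigoplus_{S\in\mathcal S}m_S\,\Pi_S$.

(ii) *Only finitely many subspaces $B$ occur, and the $x_\sigma$ lie in finitely many cosets of $\Lambda$.*

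(iii) *Each $K_H$-type occurs in only finitely many of the $\Pi_S$.*

The continuous parameters are determined by the nilpotent orbits.

**Theorem 2.** *The closure of $\chi(\mathrm{pr}\,\mathrm{AV}(\pi))$ is the image in $\mathfrak t^*/W$ of $\bigcup_{S\in\mathcal S}\vec B_S\otimes\mathbb C$. In particular, the largest dimension of a series in $\pi|_H$ is*
$$d=\dim\chi(\mathrm{pr}\,\mathrm{AV}(\pi)).$$

The case $d=0$ contains the first conjecture of Kobayashi.

**Theorem 3.** *The following are equivalent.*

(i) *$\pi|_H$ is a Hilbert direct sum of irreducible representations.*

(ii) *$V$ is an algebraic direct sum of irreducible $(\mathfrak h,K_H)$-modules.*

(iii) *$\mathrm{pr}\,\mathrm{AV}(\pi)$ lies in the nilpotent cone $\chi^{-1}(0)$.*

The second conjecture is a special case of the next result, which does not need unitarity.

**Theorem 4.** *Let $V$ be an irreducible $(\mathfrak g,K)$-module and $Y\subset V$ a nonzero finitely generated $\mathfrak h$-submodule. Then $\mathrm{AV}(Y)$ is the closure of $\mathrm{pr}\,\mathrm{AV}(V)$.*

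These theorems do not say which $\sigma$ occur, and they do not compute the constants $m_S$.

**Table 1**

| | $\pi$ | $H$ | $d$ |
|---|---|---|---|
| (1) | arbitrary | $H_{\mathbb C}$ has a dense orbit in $O_\pi$ | $0$ |
| (2) | $\mathfrak g$ simple, $O_\pi$ minimal | any symmetric subgroup | $\le 1$ |
| (3) | $\pi_1\boxtimes\pi_2$, of highest and lowest weight, of ranks $r_1,r_2$ | the diagonal in $U(p,q)^2$ | $\min(r_1,r_2)$ |

## 2. Explanation of the table

Case (1) is that of the shared orbits of [3]. A homogeneous $H_{\mathbb C}$-invariant of positive degree is constant on the cone $\overline{O_\pi}$, so it vanishes there. Thus, for every real form, every unitary representation attached to a shared orbit decomposes discretely.

In (2) let $\iota$ be the involution defining $H$, so that $\mathrm{pr}(e)=(e+\iota e)/2$. Two minimal nilpotent elements generate either a long root $\mathfrak{sl}(2)$ or an algebra of nilpotent elements. Hence $\mathrm{pr}(e)$ is nilpotent or conjugate to a multiple of a long coroot. The map $\mathfrak h/\!/H_{\mathbb C}\to\mathfrak g/\!/G_{\mathbb C}$ is finite, so $d\le1$. The spectrum therefore consists of points and lines.

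In (3) the variety $\mathrm{AV}(\pi)$ consists of pairs $(a,b)$, where $a$ is a $p\times q$ matrix of rank at most $r_1$ and $b$ is a $q\times p$ matrix of rank at most $r_2$. The map $\chi\circ\mathrm{pr}$ records the eigenvalues of $ab$. Of these, $\min(r_1,r_2)$ are arbitrary and the rest are zero.

## 3. Methods of proof

The proof has an algebraic half and an analytic half.

The algebraic half is Theorem 4. We prove it by comparing associated varieties with supports over the $p$-center in characteristic $p$. See [17] for this point of view.

The analytic half starts from the spectral measure of $Z(\mathfrak h)$ on a $K$-finite vector. Its Laplace transform is obtained from a matrix coefficient by averaging over a *compact* real form of $H_{\mathbb C}$, and so is regular holonomic. We then recover the measure by shifting contours, as in Langlands [19] and Heckman–Opdam [9].

All $D$-modules are algebraic. Regular holonomic modules are stable under subquotients, tensor products, and inverse and direct images [10]. So are those of geometric origin [2, 6.2.4], and these have quasi-unipotent local monodromy.

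### 3.1. Proof of Theorem 4

Let $V_0$ be a finite-dimensional generating subspace of $Y$. It also generates $V$ over $U(\mathfrak g)$. Filter $Y$ by $U_n(\mathfrak h)V_0$ and $V$ by $U_n(\mathfrak g)V_0$. A homogeneous element of $S(\mathfrak h)$ that kills $\operatorname{gr}Y$ kills the generators of $\operatorname{gr}V$. Hence $\mathrm{pr}\,\mathrm{AV}(V)\subset\mathrm{AV}(Y)$, as in [14].

Suppose the theorem fails. Then there are a homogeneous $f\in S(\mathfrak h)$ that kills $\operatorname{gr}V$ and a point $\xi\in\mathrm{AV}(Y)$ with $f(\xi)=1$.

Choose a finitely generated ring $R\subset\mathbb C$ over which $G_{\mathbb C}$ is split and over which the following are defined: the subgroups $H_{\mathbb C}$ and $K_{\mathbb C}$; the data $f,\xi,V_0$; a weight representing the infinitesimal character of $V$; and a finite $K_{\mathbb C}$-equivariant presentation of $V$. We obtain modules $Y_R\subset V_R$, generated by $V_{0,R}$ over $U(\mathfrak h_R)$ and $U(\mathfrak g_R)$. After enlarging $R$, we may assume that $f$ kills $\operatorname{gr}V_R$. By generic freeness we may also assume that $\operatorname{gr}Y_R$ and $\operatorname{gr}V_R$ are $R$-free.

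Consider a second filtration,
$$F_n=U(\mathfrak h_R)\,U_n(\mathfrak g_R)\,V_{0,R},\qquad F_0=Y_R .$$
Its associated graded module is finitely generated over the enveloping algebra of $\mathfrak h_R\ltimes(\mathfrak g_R/\mathfrak h_R)$, where the second factor is abelian. By generic freeness we may assume that this module is $R$-free as well. Then $V_R/Y_R$ is flat over $R$. So for every field $k$ over $R$,
$$Y_k\to V_k\quad\text{is injective.}\tag{1}$$

There are homomorphisms $R\to\mathbb F_p$ for arbitrarily large primes $p$: map $R$ to a number field and take a completely split prime. Choose one, and put $k=\overline{\mathbb F}_p$.

Let $Z_p\subset U(\mathfrak g_k)$ be the central subalgebra generated by the elements $x^p-x^{[p]}$. Let $\Sigma$ be the support of the finite $Z_p$-module $V_k$, regarded through Frobenius as a subset of $\mathfrak g_k^*$. Since $K_k$ acts on $V_k$, the set $\Sigma$ is $K_k$-stable and lies in $\mathfrak k_k^\perp$. Since the infinitesimal character is $\mathbb F_p$-rational, $\Sigma$ lies in the nilpotent cone [11, §9].

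Over $\mathbb C$, the nilpotent part of $\mathfrak k^\perp$ is a finite union of $K_{\mathbb C}$-orbits, each through a point that is rescaled by a cocharacter of $K_{\mathbb C}$. This remains true for large $p$. Hence $\Sigma$ is a cone. The support of $\operatorname{gr}V_k$ is the asymptotic cone of $\Sigma$, and therefore equals $\Sigma$.

Let $\tilde f\in Z_p\cap U(\mathfrak h_k)$ be the homogeneous polynomial in the $x^p-x^{[p]}$ whose symbol is $f^p$. It vanishes on $\Sigma$, so it acts nilpotently on $V_k$. By (1) it acts nilpotently on $Y_k$. Thus $f$ acts nilpotently on $\operatorname{gr}Y_k$.

But the fiber of $\operatorname{gr}Y_R$ at $\xi$ is a finite $R$-module of positive rank. So $\xi_k$ lies in the support of $\operatorname{gr}Y_k$, while $f(\xi_k)=1$. This is a contradiction. ∎

### 3.2. Measures with regular holonomic Laplace transform

Call a subset of $\mathfrak t^*$ *orthogonal* if it has the following two properties.

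- Its real part is bounded.
- There are finitely many affine subspaces $B_j\subset E$ such that each of its points $x+iy$ satisfies $y\in B_j$ and $x\perp\vec B_j$ for some $j$.

An *arrangement* is a finite union of families of hyperplanes
$$\langle\nu,X\rangle=c+n,\qquad n\in\mathbb Z,$$
with $X$ a nonzero cocharacter of $T$ and $c\in\mathbb C$. Its *flats* are the nonempty intersections of its hyperplanes, including $\mathfrak t^*$ itself.

For a flat $L$, put $B_L=\operatorname{Im}L$, and let $x_L$ be the point of $\operatorname{Re}L$ nearest to $0$. The orthogonal set $x_L+iB_L$ is called the *tempered form* of $L$. Call a function on $B_L$ *meromorphic* if it is a real analytic function divided by a nonzero polynomial.

**Theorem 5.** *Let $\mathcal M$ be a regular holonomic $D(T)$-module consisting of germs of holomorphic functions at $1$. Then there is an arrangement $\mathcal A$ with the following property.*

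*Let $\mu$ be a positive measure on $\mathfrak t^*$ with orthogonal support, on which $(\nu,\nu)$ is real. Assume that $\int e^{\varepsilon|\nu|}d\mu<\infty$ for some $\varepsilon>0$, and that the germ of*
$$u(\exp Y)=\int e^{\nu(Y)}\,d\mu(\nu)$$
*lies in $\mathcal M$. Then $\mu$ is a finite sum of measures on tempered forms of flats of $\mathcal A$, each with a meromorphic density with respect to Lebesgue measure.*

*If $\mathcal M$ is of geometric origin, the constants $c$ can be taken rational.*

We first prove a uniqueness statement. By an *exponential polynomial* we mean a linear combination of functions $q(\nu)e^{\nu(Y)}$, with $q$ a polynomial and $Y\in E^*$. A distribution is *rapidly decreasing* if it is a finite sum of derivatives of measures all of whose moments are finite.

**Lemma.** *Let $m$ be a positive measure on $E+iE$ with finite moments. Let $\Theta=\sum_{x\in\Xi}\delta_x\otimes\Theta_x$, where $\Xi\subset E$ is finite and each $\Theta_x$ is a rapidly decreasing distribution in the imaginary variable. Suppose that $m$ and $\Theta$ have orthogonal supports and agree on exponential polynomials. Then $m=\Theta$.*

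*Proof.* We use induction on $\dim E$. Subtract from both sides the restriction of $m$ to $\Xi+iE$, and discard those $x$ with $\Theta_x=0$. Now $m(\Xi+iE)=0$, and we must show that $m$ and $\Theta$ both vanish.

Suppose they do not. Let $x_0$ be a point of largest norm in the union of $\Xi$ and the closure of $\operatorname{Re}(\operatorname{supp}m)$. It is enough to prove that $m=\Theta$ where $\operatorname{Re}\nu$ is near $x_0$. Indeed, both then vanish there, contrary to the choice of $x_0$. If $x_0=0$, this is the injectivity of the Fourier transform.

Let $x_0\ne0$. Put
$$s(\nu)=(\nu,x_0),\qquad \Omega=\{z\in\mathbb C:\operatorname{Re}z>|x_0|^2-\eta\}.$$
A point $x+iy$ of either support with $s(x+iy)\in\Omega$ satisfies $|x-x_0|^2<2\eta$. So for small $\eta$ only those $B_j$ with $x_0\perp\vec B_j$ are involved, and $(y,x_0)$ is constant on each of these. Hence the images under $s$ of the two supports meet $\Omega$ inside finitely many bounded horizontal segments. The image of $\operatorname{supp}\Theta$ meets $\Omega$ in a finite set $Q$.

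For an exponential polynomial $f$, put
$$C_f(z)=\Big\langle m-\Theta,\ \frac{f}{z-s}\Big\rangle .$$
For large $\operatorname{Re}z$ this equals $\int_0^\infty e^{-tz}\langle m-\Theta,fe^{ts}\rangle\,dt$, which is zero. The complement of the segments in $\Omega$ is connected, so $C_f=0$ there.

Take $f=1$. The Cauchy transform of $s_*m$ agrees almost everywhere on $\Omega\setminus Q$ with a holomorphic function. Applying $\bar\partial$ shows that $s_*m$ vanishes on $\Omega\setminus Q$. Since $m$ is positive, $m$ vanishes on $s^{-1}(\Omega\setminus Q)$.

Now take the residue of $C_f$ at $s_0\in Q$. It shows that the parts of $m$ and $\Theta$ carried by $\{s=s_0\}$ agree on every $f$. Write these parts as
$$\delta_{s_0}\otimes m'\qquad\text{and}\qquad\sum_k\partial_{\operatorname{Im}s}^k\delta_{s_0}\otimes\Theta'_k,$$
with $m'$ and $\Theta_k'$ on the complexification of $x_0^\perp$. Their supports are orthogonal, because the relevant $\vec B_j$ lie in $x_0^\perp$.

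Test against $(s-s_0)^kf'$, where $f'$ is an exponential polynomial in the remaining variables. The induction hypothesis gives $\Theta_0'=m'$, and $\Theta'_k=0$ for $k>0$. So $m=\Theta$ on $s^{-1}(\Omega)$. ∎

*Proof of Theorem 5.*

*Step 1: Mellin transforms.* Choose a basis of $\Lambda$. This gives coordinates $t_j=e^{Y_j}$ on $T\subset(\mathbb P^1)^r$. The function $u$ is real analytic on $T^+=\mathbb R_{>0}^r$, and its derivatives in $Y$ are $O(e^{C|Y|})$ for a fixed $C$.

Choose a smooth function $\beta$ on $\mathbb R$ that vanishes on $(-\infty,-1]$ and satisfies $\beta(a)+\beta(-a)=1$. For $\epsilon\in\{\pm1\}^r$ put
$$M_\epsilon(\nu)=\int u(\exp Y)\,e^{-\nu(Y)}\prod_j\beta(\epsilon_jY_j)\,dY .$$
This converges when all $\epsilon_j\operatorname{Re}\nu_j$ are large. We continue it by the method of [1].

Outside a hypersurface defined over $\mathbb R$, the module $\mathcal M$ is a connection with regular singularities. Resolve over $\mathbb R$ the union of this hypersurface and the boundary of $T$. Cover the compact real locus of the resolution by finitely many charts, in each of which the divisor lies in $z_1\cdots z_r=0$.

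On each orthant of a chart lying over $T^+$, the function $u$ is a finite sum of terms $|z|^a(\log|z|)^kg(z)$ with $g$ analytic [4]. Modulo $\mathbb Z^r$, the exponents $a$ lie in a finite set determined by the local monodromy of $\mathcal M$. They are rational if $\mathcal M$ is of geometric origin. Also
$$e^{-\nu(Y)}=e^{\nu(b(z))}\prod_j|z_j|^{-\langle\nu,X_j\rangle},$$
where $b$ is real analytic with values in $E^*$ and the $X_j$ are cocharacters.

Use a partition of unity and integrate by parts in each $z_j$. To treat the terms separately, insert a factor $|z_1\cdots z_r|^\zeta$ with $\operatorname{Re}\zeta$ large, and take the constant term at $\zeta=0$ afterwards. We find that $M_\epsilon$ is meromorphic on $\mathfrak t^*$. Its poles lie on the hyperplanes $\langle\nu,X_j\rangle\in a_j+\mathbb Z$ with $X_j\neq0$. These form an arrangement $\mathcal A$ depending only on $\mathcal M$. On any tube of bounded real part, $M_\epsilon$ becomes holomorphic and polynomially bounded after multiplication by a product of equations of these hyperplanes.

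*Step 2: residues.* Let $f$ be $e^{(\nu,\nu)}$ times an exponential polynomial. Fourier inversion gives
$$\int f\,d\mu=(2\pi)^{-r}\sum_\epsilon\int_E(fM_\epsilon)(\xi_\epsilon+iy)\,dy,$$
where $\xi_\epsilon\in E$ is a generic point of the domain of convergence.

Move each $\xi_\epsilon$ along a generic path to a generic point near $0$. Each time the real part of a hyperplane is crossed, we pick up a residue. It is a finite sum of integrals of $(Df)g$ over a contour in that hyperplane. Here $D$ is a constant coefficient differential operator, and $g$ has poles and bounds of the kind described in Step 1.

Repeat the process in each flat $L$ so obtained, moving the contour to a generic point near $x_L$. This ends after finitely many steps, with
$$\int f\,d\mu=\sum\ \lim_{t\downarrow0}\int_{B_L}\big((Df)\,g\big)(x_L+t\eta+iy)\,dy.\tag{2}$$
The sum is over finitely many tuples $(L,D,g,\eta)$, with $\eta\in\vec B_L$ generic.

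The boundary value of $g$ is a tempered distribution on $B_L$. Since $f$ is holomorphic, $D$ can be written using derivatives in the imaginary directions. So the right side of (2) is $\langle\Theta,f\rangle$, where $\Theta=\sum_x\delta_x\otimes\Theta_x$ is a finite sum, each $\Theta_x$ is tempered, and the support is orthogonal.

Apply the lemma to $e^{(\nu,\nu)}\mu$ and $e^{(\nu,\nu)}\Theta$. The first is positive because $(\nu,\nu)$ is real on its support. We conclude that $\mu=\Theta$.

*Step 3: densities.* Fix $x$. We now know that $\Theta_x$ is a measure on $E$. The hyperplanes of $\mathcal A$ that meet $x+iE$ give a finite real arrangement in $E$. For one of its flats $B$, let $B^\circ$ be the complement in $B$ of the hyperplanes not containing $B$. The sets $B^\circ$ partition $E$.

Write $y=(y',y'')$ with $y'\in B$ and $y''\perp\vec B$. Near $B^\circ$, only the terms of (2) with $B_L\supset B$ contribute. Separate the polar hyperplanes containing $B$ from the others. This gives, near all of $B^\circ$, one finite expression
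$$\Theta_x=\sum_j h_j(y)\,P_j(y'').$$
Each $P_j$ is a homogeneous distribution of integer degree. Each $h_j$ is a real analytic function divided by a polynomial with no zeros on $B^\circ$.

Take $\psi\in C_c^\infty(B^\circ)$ and a cutoff function $\kappa$ equal to $1$ near $0$. By dominated convergence,
$$\langle\Theta_x,\psi(y')\kappa(y''/\delta)\rangle\longrightarrow\int_{B^\circ}\psi\,d\Theta_x\qquad(\delta\to0).$$
By Taylor expansion in $y''$, the left side equals
$$\sum_{k\le0}\delta^k\int\psi\,\rho_k\,dy'+O(\delta).$$
The sum is finite, and each $\rho_k$ is a fixed linear combination of normal derivatives of the $h_j$. Hence $\Theta_x|_{B^\circ}=\rho_0\,dy'$, with $\rho_0$ meromorphic on $B$.

If $\rho_0\ne0$, all of $x+iB$ lies in the support of $\mu$. Orthogonality then gives $x\perp\vec B$. So $x+iB$ is the tempered form of a flat of $\mathcal A$. ∎

### 3.3. From measures to representations

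For vectors $v,w$ in a unitary representation $\pi$, put $\varphi_{v,w}(h)=\langle\pi(h)v,w\rangle$. Theorem 1 is an instance of the following result.

**Theorem 6.** *Let $\pi$ be a unitary representation of $H$. Let $V$ be a dense $(\mathfrak h,K_H)$-submodule of countable dimension, consisting of analytic vectors. Assume that the germs at $1$ of the $\varphi_{v,w}$, for $v,w\in V$, generate a regular holonomic $D(H_{\mathbb C})$-module $\mathcal F$. Then $\pi$ satisfies the conclusions of Theorem 1.*

*If $\mathcal F$ is of geometric origin, then every $B$ is a linear subspace, and all the $x_\sigma$ lie in $\frac1N\Lambda$ for one integer $N$.*

*Proof.* Decompose $\pi$ into irreducibles and pass to infinitesimal characters. Each $v\in V$ gives a finite positive $W$-invariant measure $\mu_v$ on $\mathfrak t^*$, with
$$\langle zv,v\rangle=\int z(\nu)\,d\mu_v(\nu),\qquad z\in Z(\mathfrak h).$$
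We verify the hypotheses of Theorem 5, with one module $\mathcal M$ for all $v$.

*Step 1: support and decay.* Suppose $I(P,\sigma,y)$ contains a given $K_H$-type. Then $\sigma$ contains one of finitely many $(K_H\cap M)$-types. Since $\sigma$ is unitary, its Casimir eigenvalue is at most that of $K_H\cap M$ on this type. Therefore
$$|x_\sigma|\ \text{ is bounded in terms of the }K_H\text{-type.}\tag{3}$$
By (R) and (3), $\mu_v$ has orthogonal support, and $(\nu,\nu)$ is real on it.

Let $\omega$ be the Casimir element of $\mathfrak h$. Since $v$ is analytic, $\|\omega^nv\|\le C^{n+1}(2n)!$. Together with (3), this gives $\int e^{\varepsilon|\nu|}d\mu_v<\infty$ for some $\varepsilon>0$.

*Step 2: the Laplace transform.* Let $H_c$ be a compact real form of $H_{\mathbb C}$. For a holomorphic germ $\varphi$ at $1$, put
$$\varphi^\natural(t)=\int_{H_c}\varphi(ktk^{-1})\,dk,\qquad t\in T\text{ near }1.$$
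Put also
$$\Delta=\prod_{\alpha>0}(e^{\alpha/2}-e^{-\alpha/2}),\qquad \varpi=\prod_{\alpha>0}\partial_{\alpha^\vee}.$$
Harish-Chandra's radial component formula says that $\Delta\cdot(z\varphi)^\natural=z(\partial)(\Delta\varphi^\natural)$ for $z\in Z(\mathfrak h)$. Also $\varpi(\Delta f)(1)=c_0f(1)$ for every germ $f$ on $T$, with a constant $c_0\neq0$.

It follows that the $W$-invariant germ $u_v=c_0^{-1}\varpi(\Delta\varphi_{v,v}^\natural)$ satisfies $(z(\partial)u_v)(1)=\langle zv,v\rangle$. An invariant germ is determined by its invariant derivatives at $1$. Hence
$$u_v(\exp Y)=\int e^{\nu(Y)}\,d\mu_v(\nu).$$

Let $\mathcal F'$ be the inverse image of $\mathcal F$ under the map $H_{\mathbb C}\times T\to H_{\mathbb C}$, $(k,t)\mapsto ktk^{-1}$. Its elements define holomorphic functions near $H_c\times\{1\}$. Integration over $H_c$ is $D(T)$-linear, and it kills invariant derivatives in $k$. So it factors through $\mathcal F'/\mathfrak h\mathcal F'$, which is the top cohomology of the direct image of $\mathcal F'$ on $T$.

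Thus all the $\varphi_{v,v}^\natural$ lie in one regular holonomic module of germs. Multiplication by $\Delta$ requires only a twist by a rank one connection with monodromy $\pm1$. So all the $u_v$ lie in one regular holonomic module $\mathcal M$. It is of geometric origin if $\mathcal F$ is.

*Step 3: the series.* Apply Theorem 5. Let $\mathcal L$ be the set of tempered forms that occur with nonzero density in some $\mu_v$. Since $V$ is dense, the measure class of $\pi$ on $\mathfrak t^*/W$ is the sum of the Lebesgue classes on the members of $\mathcal L$.

Fix $x+iB\in\mathcal L$. By (R), an irreducible unitary representation with infinitesimal character $x+iy$ has the form $I(P,\sigma,wy)$, with $w\in W$ and $x_\sigma=wx$. There are finitely many such triples $(P,\sigma,w)$. For each, the set of $y\in B$ for which $wy$ is a regular point of $\mathfrak a_P^*$ is either null or conull. Keep the triples of the second kind. They give families $\tau_1(y),\dots,\tau_n(y)$, each of which is a series.

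Each family is realized on a fixed $K_H$-module, on which $U(\mathfrak h)$ acts polynomially in $y$. Put $\mathcal R=U(\mathfrak h)^{K_H}$. If an irreducible $(\mathfrak h,K_H)$-module contains the $K_H$-type $\gamma$, then its multiplicity space for $\gamma$ is a simple $\mathcal R$-module, and this determines the module. Isomorphism of two such simple modules is the equality of their traces, which is a polynomial condition on $y$.

So two families either agree identically or differ almost everywhere. The same holds after reparametrization by an element of $W$. In particular, distinct series are mutually singular. Discard repetitions among the $\tau_j$.

*Step 4: multiplicities.* For almost every $y\in B$, the fiber of $\pi$ at $x+iy$ is $\bigoplus_j m_j(y)\tau_j(y)$. This fiber is the completion of $V$ for a semidefinite Hermitian form $\langle\ ,\ \rangle_y$. We may take $\langle v,v\rangle_y$ to be the density of $\mu_v$ on $x+iB$. By polarization, every $\langle v,w\rangle_y$ is meromorphic in $y$.

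Fix $j$ and a $K_H$-type $\gamma$ of $\tau_j$. For generic $y$, the map
$$\mathcal R\to\prod_l\operatorname{End}\operatorname{Hom}_{K_H}(\gamma,\tau_l(y))$$
is surjective, by the density theorem. Hence there is $a(y)\in\mathcal R\otimes\mathbb C[B]$ that acts as a nonzero polynomial scalar on the $j$th factor and as zero on the others.

Consider the form $\langle a(y)v,w\rangle_y$ on the $\gamma$-isotypic part of $V$. For almost every $y$, its rank is $m_j(y)$ times the dimension of the $\gamma$-isotypic part of $\tau_j$. Its countably many minors are meromorphic on $B$, so each vanishes identically or almost nowhere. Therefore $m_j$ is constant almost everywhere. This proves (i).

The flats of $\mathcal A$ fall into finitely many classes modulo $\Lambda$. Orthogonal projection to a rational subspace carries $\Lambda$ into a lattice $\frac1N\Lambda$. These two facts give (ii). Statement (iii) follows from (ii) and (3).

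Finally, if the constants $c$ are rational, then every $B_L$ is linear and every $x_L$ is rational. ∎

### 3.4. Proofs of Theorems 1, 2, and 3

*Proof of Theorem 1.* The $K$-finite vectors of $\pi$ are analytic. Their matrix coefficients generate a cyclic $D(G_{\mathbb C})$-module. It is equivariant for $K_{\mathbb C}\times K_{\mathbb C}$, and $Z(\mathfrak g)$ acts on it locally finitely. Every such module is regular holonomic [6]. The restrictions of the matrix coefficients to $H_{\mathbb C}$ lie in a quotient of its inverse image. So Theorem 6 applies. ∎

*Proof of Theorem 2.* Take $v\neq0$ in $V$. Put $Y=U(\mathfrak h)v$, and let $J\subset Z(\mathfrak h)$ be the annihilator of $v$. Since $\|zv\|^2=\int|z|^2d\mu_v$, the zero set of $J$ is the Zariski closure of $\operatorname{supp}\mu_v$. By Theorem 5 this is a finite union of flats. Its asymptotic cone $C_v\subset\mathfrak t^*/W$ is the image of the union of their directions.

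We claim that $C_v$ is the closure of $\chi(\mathrm{AV}(Y))$. The symbol of an element of $J$ kills $\operatorname{gr}Y$, so $\chi(\mathrm{AV}(Y))\subset C_v$.

For the converse, take a $K_H$-stable good filtration of $Y$. Let $Y_0$ be a finite sum of $K_H$-isotypic components that contains $v$. Then $\operatorname{gr}Y_0$ is finite over $S(\mathfrak h/\mathfrak k_H)^{K_H}$, and hence over $S(\mathfrak h)^H=\operatorname{gr}Z(\mathfrak h)$. So the filtration is good for the $Z(\mathfrak h)$-module $Y_0$, whose annihilator is $J$. Thus $C_v$ is the support of $\operatorname{gr}Y_0$, and this lies in the closure of $\chi(\mathrm{AV}(Y))$.

By Theorem 4, $C_v$ is therefore the closure of $\chi(\mathrm{pr}\,\mathrm{AV}(\pi))$, for every $v\ne0$. The flats occurring for the various $v$ are exactly those of the series in $\mathcal S$. ∎

*Proof of Theorem 3.* By Theorems 1 and 2, each of (i) and (iii) says that all the series are points. Equivalently, every $\mu_v$ has finite support, that is, $Z(\mathfrak h)$ acts locally finitely on $V$.

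This last condition follows from (ii). Conversely, it makes each $U(\mathfrak h)v$ a Harish-Chandra module of finite length. Such a module is unitary, hence semisimple, and (ii) follows. ∎

## 4. An application to homogeneous spaces

Theorem 6 also applies to harmonic analysis. Let $H_{\mathbb C}$ act on a smooth quasi-projective variety $X_{\mathbb C}$, with everything defined over $\mathbb R$. Let $X$ be a union of connected components of the real locus, and let $L^2(X)$ be the space of square-integrable half-densities. For example, $X$ may be $H/(H\cap Q_{\mathbb C})$ for any algebraic subgroup $Q_{\mathbb C}$ defined over $\mathbb R$. We do not assume that $X$ is spherical, so the multiplicities may be infinite.

**Theorem 7.** *The representation $L^2(X)$ satisfies the conclusions of Theorem 1. Every $B$ is a rational linear subspace, and all the $x_\sigma$ lie in one lattice $\frac1N\Lambda$. In particular, the irreducible subrepresentations of $L^2(X)$ have infinitesimal characters in $\frac1N\Lambda$, and only finitely many inequivalent ones contain a given $K_H$-type.*

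For real spherical spaces, the reality and lattice property of these infinitesimal characters, and the finiteness statement, are in [18].

*Proof.* By equivariant completion and resolution, $X_{\mathbb C}$ is open in a smooth projective $H_{\mathbb C}$-variety $\overline X\subset\mathbb P^n$ defined over $\mathbb R$, with a normal crossing divisor as boundary.

Choose a $K_H$-invariant positive quadratic form on $\mathbb R^{n+1}$. It gives a Riemannian density $dx$ on $\overline X(\mathbb R)$, whose square is a rational section of the square of the canonical bundle. Remove from $\overline X$ the quadric and the zeros of this section. We obtain a $K_H$-stable affine open set $X_0$ that contains the compact manifold $\overline X(\mathbb R)$.

Identify $L^2(X)$ with $L^2(X,dx)$. Then
$$(\pi(h)f)(x)=j(h,x)^{1/2}f(h^{-1}x),$$
where $j^2$ is regular and invertible on the open set
$$\mathcal U=\{(h,x)\in H_{\mathbb C}\times X_0:\ h^{-1}x\in X_0\}.$$
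Let $V$ be the image of $\mathbb C[X_0]$ in $L^2(X)$. It is an $(\mathfrak h,K_H)$-module. It is dense by the Stone–Weierstrass theorem. Its vectors are analytic because $\overline X(\mathbb R)$ is compact.

The integrands $j(h,x)^{1/2}f(h^{-1}x)\overline{f'(x)}$ of its matrix coefficients all lie in one $D$-module on $H_{\mathbb C}\times X_0$. This is the direct image from $\mathcal U$ of a rank one connection with finite monodromy.

The density $1_X\,dx$ is annihilated by $\mathrm{Lie}_\xi-\operatorname{div}\xi$ for every regular vector field $\xi$ on $X_0$ tangent to the boundary divisor. So the $D$-module it generates is a quotient of the extension by zero of a rank one connection with monodromy $\pm1$.

Both modules are of geometric origin. By Stokes' theorem, integration over $\overline X(\mathbb R)$ factors through the top cohomology of the direct image of their tensor product on $H_{\mathbb C}$. Hence the matrix coefficients of $V$ generate a regular holonomic module of geometric origin, and Theorem 6 applies. ∎
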